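\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\fr}{\mathfrak{f}}
\DeclareMathOperator{\OB}{OB}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Symplectic foliations on almost contact five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on any closed oriented $5$-manifold, all but finitely many homotopy classes of almost contact structures contain a codimension-one symplectic foliation. In particular, every closed almost contact $5$-manifold with $b_2>0$ carries a regular Poisson structure of corank one, whatever its fundamental group. On simply connected $5$-manifolds we show that there are no exceptional classes.
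\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the existence problem for \emph{symplectic foliations}: smooth cooriented foliations of codimension one, together with a smoothly varying symplectic form on the leaves. On an oriented manifold these are the same as regular Poisson structures of corank one. Like a contact structure, a symplectic foliation has an underlying almost contact structure. The problem is to decide which almost contact structures on closed manifolds arise in this way, up to homotopy. We treat dimension five, the first in which the leafwise closedness of the form is a constraint.

We borrow some terminology from Moreno's work on algebraic torsion \cite{Mo}, which builds on \cite{LVW,Wen}. There a contact manifold is cut into a surface fibration, the \emph{paper}, and a circle fibration, the \emph{spine}. The contact form is then traded for a stable Hamiltonian structure whose hyperplanes are tangent to the surfaces, so that these become leaves of a foliation. In \cite{Mo} the leaves are holomorphic curves, and the structure remains contact along the spine.

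We obtain a similar structure on the binding of a $5$-dimensional open book when we remove the spine, using a handle of Eliashberg \cite{El}. The stabilizing $1$-form is then closed everywhere, which is what Mitsumatsu's construction of symplectic foliations \cite{Mit} requires. Removing the spine changes the $5$-manifold by a surgery on a circle. Most of our work goes into undoing this surgery by a Dehn twist.

\subparagraph*{On the problem.} Every hyperplane field on a closed manifold is homotopic to a foliation \cite{Th}, which settles the problem in dimension three. On open manifolds, symplectic foliations satisfy an $h$-principle \cite{FF}. No such principle is known on closed manifolds of dimension at least five, and even $S^5$ was open until Mitsumatsu found leafwise symplectic forms on Lawson's foliation \cite{Mit}. His construction was developed by Mori \cite{Mori} and Osorno Torres \cite{OT}, and was related to elliptic Lefschetz fibrations in \cite{KKMM}.

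The closest earlier work known to us is by Gironella and Toussaint \cite{GT}. They construct \emph{conformal} symplectic foliations, a weaker structure, on all simply connected almost contact $5$-manifolds, and symplectic foliations on a large subfamily of them. To our knowledge, no existence theorem was available for $5$-manifolds with arbitrary fundamental group. For contact structures, by contrast, existence holds in every homotopy class \cite{CPP,BEM}.

\subparagraph*{Statement of results.} Throughout, $M$ is a closed, connected, oriented $5$-manifold, and $\Sigma_h$ is the closed oriented surface of genus $h$.

\begin{defn}
A class $c\in H^2(M;\Z)$ is \emph{large} if it violates the Milnor--Wood inequality on some surface, that is, if there is a continuous map $f:\Sigma_h\to M$ with
$$|\langle c,f_*[\Sigma_h]\rangle|>\max\{0,2h-2\}.$$
\end{defn}

For instance, $c$ is large if it is non-zero on a sphere or on a torus.

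\begin{thm}\label{main}
Every almost contact structure on $M$ whose first Chern class is large is homotopic to a symplectic foliation.
\end{thm}

\begin{cor}\label{finite}
All but finitely many homotopy classes of almost contact structures on $M$ contain a symplectic foliation. If $b_2(M)>0$, then $M$ admits a symplectic foliation if and only if it admits an almost contact structure.
\end{cor}

In particular, $M\#(S^2\times S^3)$ has a symplectic foliation whenever $M$ is almost contact. When $M$ is simply connected, the only class which is not large is zero. We treat it separately, and obtain a complete answer in this case.

\begin{thm}\label{simply}
Every almost contact structure on a closed simply connected $5$-manifold is homotopic to a symplectic foliation.
\end{thm}

The foliations we construct are of class $C^\infty$ and have exactly one compact leaf.

The main step towards Theorem \ref{main} takes place on a surface. Write the page of a Giroux open book as a Lefschetz fibration with fiber $P$. The Dehn twist we need exists as soon as two vanishing cycles cobound a pair of pants with $\partial P$. We produce such a pair after stabilization, through a calculus which turns identities between words into vanishing cycles. It rests on the generation theorem of Calderon and Salter for framed mapping class groups \cite{CS}. No holomorphic curves are used.

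\subparagraph*{What remains open.} We do not decide the finitely many remaining classes when $\pi_1(M)\neq1$. In particular, we prove nothing when $\pi_1(M)\ne1$ and $b_2(M)=0$, nor in dimensions above five. Largeness is the natural limit of the proof of Theorem \ref{main}: its leaves contain nodal fibers of arithmetic genus $g\geq2$, on which $c_1=2-2g$, and normalizing an irreducible one shows that $c_1$ is large.

\section*{Guide to the document}

Sections \ref{fibred}--\ref{spine} reduce Theorem \ref{main} to finding a pair of vanishing cycles. The calculus is developed in Sections \ref{framed} and \ref{calculus}. The hypothesis on $c_1$ enters in Section \ref{model}, and Theorem \ref{main} and Corollary \ref{finite} are proved in Section \ref{proofmain}. Section \ref{sc} proves Theorem \ref{simply}.

\paragraph*{Basic notions}

An almost contact structure on $M$ is a cooriented hyperplane field with a symplectic bundle structure, inducing the given orientation. Since $SO(5)/U(2)=\mathbb{CP}^3\to\mathbb{CP}^\infty$ is $7$-connected, homotopy classes of almost contact structures correspond bijectively to $\mathrm{spin}^c$ structures.

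If $\psi$ is a diffeomorphism of a compact $4$-manifold $W$ supported in the interior, then $\OB(W,\psi)$ denotes the union of its mapping torus with $\partial W\times\D^2$. We call a Weinstein domain $W$ a \emph{page} of a contact manifold $(M,\xi)$ if $(M,\xi)$ is the contact open book of some compactly supported exact symplectomorphism of $W$.

Let $P$ be a compact, connected, oriented surface with boundary, and let $c_1,\dots,c_k\subset P$ be homologically non-trivial simple closed curves. We write $W(P;c_1,\dots,c_k)$ for the Weinstein total space of the Lefschetz fibration over $\D^2$ with these vanishing cycles \cite{GP}. Its boundary consists of a paper, fibered by copies of $P$, and the spine $\partial P\times\D^2$. A \emph{band} is a $2$-dimensional $1$-handle, and $T_c$ is the Dehn twist along a curve $c$. A \emph{framing} of $P$ is a nowhere vanishing vector field. It gives each oriented curve a winding number $\wind(c)$. By Poincar\'e--Hopf, the boundary winding numbers of a subsurface add up to its Euler characteristic.

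We use the following standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Every almost contact structure on $M$ is homotopic to a contact structure $\xi$ \cite{CPP,BEM}, and $(M,\xi)$ has a page $W$ \cite{Gi,HH}. The $\mathrm{spin}^c$ structure of $\xi$ restricts to the canonical one of $W$. The inclusion $W\to M$ is $2$-connected, because $M$ is built from $W\times[0,1]$ with handles of index at least $3$.

\item\label{F2} A page remains a page after a Weinstein homotopy. It also remains a page after attaching a Weinstein $2$-handle along the Legendrian boundary of an embedded Lagrangian disc. This is positive stabilization \cite{Gi,vK}.

\item\label{F3} Up to Weinstein homotopy, $W(P;c_1,\dots,c_k)$ is unchanged by Hurwitz moves and by \emph{Lefschetz stabilization}, which adds a band to $P$ together with a vanishing cycle running over that band once \cite{GP}.

\item\label{F4} If $W$ is obtained from $W(P;c_1,\dots,c_k)$ by attaching Weinstein $1$- and $2$-handles, then up to homotopy $W$ has a Lefschetz fibration whose fiber is $P$ with bands attached, and whose vanishing cycles include the $c_i$. Indeed, a $1$-handle amounts to a band with no new vanishing cycle. For a $2$-handle, the $3$-dimensional Giroux correspondence \cite{Gi,Et2,BHH} puts the attaching knot on a page of a positive stabilization of the boundary open book, as a homologically non-trivial curve. Such stabilizations are induced by Lefschetz stabilizations.

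\item\label{F5} For any framing of $P$, the first Chern class of $W(P;c_1,\dots,c_k)$ is represented, up to a universal sign, by the cocycle with value $\wind(c_i)$ on the $i$-th thimble \cite{EO}.
\end{enumerate}

\section{Foliations with large Chern class}

\subsection{Open books with fibered binding}\label{fibred}

Let $\pi:X\to\D^2$ be a Lefschetz fibration with \emph{closed} connected fibers, and let $N=\partial X$. Call a symplectic form $\omega$ on $X$ \emph{adapted} if
\begin{itemize}
\item it is positive on the fibers, and tames the complex structure of a Lefschetz chart at each critical point;
\item on a collar of $N$ it equals $\kappa+\pi^*\sigma$, where $\sigma$ is an area form and $\kappa$ is a closed $2$-form pulled back from $N$.
\end{itemize}
Thus $(\pi^*d\theta,\kappa)$ is a stable Hamiltonian structure on $N$ whose $1$-form is closed.

Let $\G(X,\omega)$ consist of the diffeomorphisms $\psi$ supported in the interior of $X$ for which $\omega$ and $\psi^*\omega$ are joined by a path of symplectic forms that is constant near $N$. This is a group, and it is closed under compactly supported isotopy. The following is essentially Mitsumatsu's construction \cite{Mit}; see also \cite{OT,KKMM}.

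\begin{prop}\label{glue}
If $\psi\in\G(X,\omega)$, then $\OB(X,\psi)$ has a symplectic foliation with a leaf containing $(X,\omega)$.
\end{prop}

\begin{proof}
Choose a path $\omega_t$ as above, equal to $\omega$ for $t$ near $0$ and to $\psi^*\omega$ for $t$ near $1$. It makes the fibers of the mapping torus $X\times[0,1]/(x,1)\sim(\psi(x),0)$ into a symplectic foliation.

Let $U$ be the union of $N\times\D^2$ with a boundary collar of the mapping torus. The fibration $N\to S^1$ induces a surface bundle $p$ from $U$ to a solid torus. On the collar, the leaves are the preimages of the annuli $S^1\times\{\text{radial segment}\}$, and carry the form $\kappa+p^*\sigma$. Extend these annuli to a smooth cooriented foliation of the solid torus, by letting them spiral onto the boundary of a Reeb component. Extend $\sigma$ to a leafwise area form, and pull the foliation back by $p$.

The form $\kappa+p^*\sigma$ is closed on each leaf. Since $\kappa$ comes from a $3$-manifold, its square on a leaf is $2\kappa\wedge p^*\sigma$, which vanishes nowhere.
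\end{proof}

\subsection{Twisting along matching spheres}

Consider an embedded arc in $\D^2$ which joins two critical values and avoids the others. Suppose that the two vanishing cycles are isotopic in the fiber over its midpoint. The two thimbles and the trace of an isotopy form an embedded sphere $S$ with $S\cdot S=-2$, which we call a \emph{matching sphere}. It need not be Lagrangian, and its area may be non-zero. Let $\tau_S$ be the smooth Dehn twist along $S$.

\begin{lemma}\label{twist}
For every matching sphere $S$ and adapted form $\omega$, we have $\tau_S\in\G(X,\omega)$.
\end{lemma}

\begin{proof}
Over a disc $\Delta$ around the arc, the fibration is the union of a trivial bundle and a truncation of the model $\{xy=z^2-1\}\to\mathbb{C}_z$, in which $S$ is the standard matching sphere. Exchanging the two roots gives a loop of Lefschetz fibrations, constant near $\partial\Delta$. Its monodromy $\tau$ is supported over $\Delta$, covers a half twist, and maps fibers to fibers preserving orientations. By the Picard--Lefschetz theorem, $\tau$ is isotopic to $\tau_S^{\pm1}$; see \cite{KS}.

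We now use the argument of Thurston and Gompf \cite{Go}. The closed forms $\omega_t=(1-t)\omega+t\tau^*\omega$ are positive on the fibers. At a critical point, the limits of oriented tangent planes to the fibers are exactly the complex lines, so $d\tau$ maps complex lines to complex lines. Hence every $\omega_t$ tames the complex structure near the critical points.

Let $\beta\geq0$ be a $2$-form supported in the interior of $\D^2$ and positive on $\Delta$. For $K$ large, all the forms $\omega_t+K\pi^*\beta$ are symplectic. For $t=0,1$, the forms $\omega_t+s\pi^*\beta$ are symplectic for every $s\geq0$. Concatenating these three paths joins $\omega$ to $\tau^*\omega$.
\end{proof}

\subsection{Removing the spine}\label{spine}

Given $(P;c_1,\dots,c_k)$, let $\V$ be the smallest set of isotopy classes of curves in $P$ which contains the $c_i$ and satisfies
$$c,c'\in\V\ \Longrightarrow\ T_c^{\pm1}(c')\in\V.$$
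Orientations play no role in membership of $\V$. Under Lefschetz stabilization, $\V$ can only grow.

\begin{prop}\label{criterion}
Let $W(P;c_1,\dots,c_k)$ be a page of $(M,\xi)$, with $\partial P$ connected. Suppose that two curves $a,b\in\V$ cobound a pair of pants with $\partial P$. Then $\xi$ is homotopic to a symplectic foliation.
\end{prop}

\begin{proof}
Appending to the list a copy of one of its members attaches a handle along the boundary of a thimble. By \ref{F2}, the result is again a page. Appending $c$ and $c'$, in either order, and applying a Hurwitz move puts $T_c^{\pm1}(c')$ in the list. By induction, we may assume that the list ends with $a,b$.

Realize the page as an exact Lefschetz fibration $E\to\D^2$ which is a product near $\partial P\times\D^2$ and flat near $\partial\D^2$ \cite{Se}. After conjugation by the Liouville flow, the monodromy $\phi$ of the open book is a symplectomorphism supported in the interior of $E$. Cap off the fibers, setting
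$$X=E\cup_{\partial P\times\D^2}(\D^2\times\D^2),$$
and extend the symplectic form by a product form. The result $\omega$ is adapted, and $\phi$ extends by the identity.

In the closed fiber, $a$ and $b$ cobound an annulus, which is the union of the pair of pants and the cap. The isotopy across this annulus defines a matching sphere $S$. It meets the cocore $\{0\}\times\D^2$ of the new $2$-handle transversely in one point. By Lemma \ref{twist} and Proposition \ref{glue}, the manifold $M'=\OB(X,\phi\circ\tau_S)$ has a symplectic foliation $\mathcal{F}$.

We claim that $M'\cong M$. The manifold $\OB(X,\phi)$ is obtained from $M=\OB(E,\phi)$ by attaching a $6$-dimensional $2$-handle, namely the product of the new handle with a disc. Its belt sphere meets each page in the cocore. Composing the monodromy with $\tau_S$ amounts to attaching a $3$-handle along a copy of $S$ in one page. This sphere meets the belt sphere transversely once, so the two handles cancel. The resulting cobordism $C$ from $M$ to $M'$ is therefore a product.

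Finally, extend the $\mathrm{spin}^c$ structures of $\xi$ and of $\mathcal{F}$ over $C$. Take a slightly shrunken copy of $E$ in a page away from the surgeries. Both structures restrict to the canonical structure of this copy. By \ref{F1}, the map $H^2(C;\Z)\to H^2(E;\Z)$ is injective, so they agree on $C$. Hence the diffeomorphism $M\cong M'$ given by the product structure identifies the two homotopy classes.
\end{proof}

\subsection{Framed surfaces}\label{framed}

Let $S$ be a compact connected oriented surface with non-empty boundary. Diffeomorphisms of $S$ fix $\partial S$, and framings are taken up to homotopy relative to $\partial S$. We write $\Mod(S,\fr)\subset\Mod(S)$ for the stabilizer of a framing $\fr$.

A \emph{tree} is a finite collection of simple closed curves in general position, any two meeting at most once, whose intersection graph is a tree. Let $E_{10}$ be the graph with one trivalent vertex and legs of lengths $1,2,6$. A regular neighbourhood of a tree of type $E_{10}$ has genus $5$ and connected boundary. We call a tree \emph{rich} if its graph contains $E_{10}$. We need two results.

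\begin{thm}[Randal-Williams \cite{RW}, Kawazumi \cite{Ka}]\label{arf}
If $S$ has genus at least $2$, then the framings of $S$ which agree with a given one along $\partial S$ form exactly two $\Mod(S)$-orbits. They are distinguished by a generalized Arf invariant, which can be changed by altering the framing inside any one-holed torus.
\end{thm}

\begin{thm}[Calderon--Salter {\cite[Theorem B]{CS}}]\label{cs}
Let $S$ be a regular neighbourhood of a tree whose graph contains $E_6$, and suppose that $S$ has genus at least $5$. If all curves of the tree have winding number zero for $\fr$, then their Dehn twists generate $\Mod(S,\fr)$.
\end{thm}

Theorem \ref{cs} applies to every rich tree. The next lemma is a form of the framed change-of-coordinates principle of \cite{CS}.

\begin{lemma}\label{coordinates}
Let $\Gamma\subset(S,\fr)$ be a subsurface containing a collar of $\partial S$, whose complement is connected and has genus at least $2$.
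\begin{enumerate}[label=(\roman*)]
\item Every framing of $\Gamma$ which agrees with $\fr$ along $\partial S$ equals $f^*\fr|_\Gamma$ for some $f\in\Mod(S)$.
\item If $f\in\Mod(S)$ and $f^*\fr|_\Gamma=\fr|_\Gamma$, then some element of $\Mod(S,\fr)$ agrees with $f$ on $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the closure of the complement. Since $C$ is connected, Poincar\'e--Hopf shows that a framing of $\Gamma$ as in (i) extends over $C$. Gluing maps the two $\Mod(C)$-orbits of extensions to the two $\Mod(S)$-orbits of framings. This map is onto, because $C$ contains a one-holed torus, and so it is bijective. Surjectivity gives (i). In (ii), injectivity gives $g\in\Mod(C)$ with $g^*f^*\fr=\fr$, and $f\circ g$ is as required.
\end{proof}

Together with the classification of surfaces, this has the following meaning. Any framed configuration of arcs and curves embeds with connected complement in a framed surface of large enough genus, and the embedding is unique up to $\Mod(S,\fr)$. Applying the uniqueness to a single curve, we obtain from Theorem \ref{cs}:

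\begin{cor}\label{full}
Let $S\subset P$ be a regular neighbourhood of a rich tree of curves in $\V$, framed so that these curves have winding number zero. Then $\Mod(S,\fr)$ preserves $\V$. Moreover, $\V$ contains every curve of winding number zero which is non-separating in $S$.
\end{cor}

\subsection{A calculus of vanishing cycles}\label{calculus}

\begin{defn}
A \emph{hub} for $(P;c_1,\dots,c_k)$ is a subsurface $F$ with connected boundary, such that $F$ is a regular neighbourhood of a rich tree of vanishing cycles, and $P$ is obtained from $F$ by attaching disjoint bands along $\partial F$. We always frame $P$ so that the curves of this tree have winding number zero.
\end{defn}

\subparagraph*{Enlarging a hub.} The genus of a hub can be raised by one through two Lefschetz stabilizations along a small interval $J\subset\partial F\cap\partial P$. First attach a band to $J$, with a vanishing cycle $e$ which closes up along $J$. This creates a new boundary circle. Join that circle to $J$ by a second band. As its vanishing cycle, take a curve which crosses $e$ once and the old tree once. Such a curve exists because the complement of the tree in $F$ is a collar of the circle $\partial F$. The union of $F$ and the two bands is again a hub. The other bands, and the number of components of $\partial P$, are unchanged.

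\subparagraph*{Strings and closures.} Push $F$ slightly into the interior of $P$. A \emph{string} of length $l\geq1$ is a sequence $\mathbf{s}=(\epsilon_1,\dots,\epsilon_l)$ of disjoint oriented embedded arcs outside $F$, with endpoints on $\partial F$. A \emph{closure} of $\mathbf{s}$ is an oriented simple closed curve
$$\epsilon_1\gamma_1\epsilon_2\gamma_2\cdots\epsilon_l\gamma_l,$$
where the $\gamma_i$ are disjoint arcs in $F$ whose union does not separate $F$. Equivalently, the $\gamma_i$ are linearly independent in $H_1(F,\partial F)$. A closure remains a closure when the hub is enlarged.

\begin{defn}
For $w\in\Z$, the pair $(\mathbf{s};w)$ is a \emph{relation} if some closure of $\mathbf{s}$ with winding number $w$ belongs to $\V$.
\end{defn}

Relations are preserved by isotopy and by cyclic permutation of the string. Reversing the string changes $w$ to $-w$.

For the rest of this subsection, fix $L\geq2$, assume that $F$ has genus at least $20L$, and consider only strings of length at most $L$. Each configuration in $F$ used below has first Betti number at most $12L$. Its complement therefore has genus at least $2$, and Lemma \ref{coordinates} applies.

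A \emph{block} is a regular neighbourhood $R\subset F$ of a tree of type $E_{10}$ whose curves have winding number zero. These curves lie in $\V$ by Corollary \ref{full}. A curve \emph{threads} $R$ if it meets $R$ in a single arc, which crosses the tree exactly once.

\begin{lemma}\label{blocks}
Suppose that an oriented curve $c\in\V$ threads disjoint blocks $R_1,\dots,R_l$, where $l\geq1$. Let $Z$ be a regular neighbourhood of $c\cup R_1\cup\dots\cup R_l$, and let $c'$ be an oriented non-separating curve in $Z$. If, for some $m\in\Z$,
$$[c']\equiv m[c]\ \text{ in } H_1(Z)\Big/\bigoplus_i H_1(R_i),\qquad \wind(c')=m\wind(c),$$
then $c'\in\V$.
\end{lemma}

\begin{proof}
The curve $c$ and the trees of the blocks form a rich tree in $\V$, with regular neighbourhood $Z$. Change the framing of $Z$ by the class in $H^1(Z;\Z)$ which vanishes on the blocks and takes the value $-\wind(c)$ on $c$. In the new framing, both $c'$ and all curves of the tree have winding number zero. Now apply Corollary \ref{full}.
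\end{proof}

\begin{lemma}\label{rules}
Relations obey the following rules.
\begin{enumerate}[label=(\roman*)]
\item If $(\mathbf{s};w)$ is a relation, then every closure of $\mathbf{s}$ with winding number $w$ lies in $\V$.
\item Let $\mathbf{s},\mathbf{s}'$ be disjoint strings. If two of $(\mathbf{s};w)$, $(\mathbf{s}';w')$ and $(\mathbf{s}\mathbf{s}';w+w')$ are relations, then so is the third.
\item If $\epsilon$ occurs in a relation of length two, and $\epsilon',\epsilon''$ are disjoint parallel copies of $\epsilon$, then $(\epsilon',\epsilon''^{-1};0)$ is a relation.
\item Let $(\epsilon_1,\dots,\epsilon_l;w)$ be a relation. Suppose that for each $i<l$, an interval $\delta_i\subset\partial F$ joins the end of $\epsilon_i$ to the start of $\epsilon_{i+1}$ and contains no other endpoint of the string. Let $\epsilon$ be the arc $\epsilon_1\delta_1\cdots\delta_{l-1}\epsilon_l$, with its interior pushed off $F$. Then $(\epsilon;w)$ is a relation.
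\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $c\in\V$ and $c'$ be closures with winding number $w$, and let $\gamma_i,\gamma_i'$ be their arcs in $F$. The winding numbers of $\gamma'_i$ and $\gamma_i$ differ by integers $d_i$ with $\sum d_i=0$.

There are disjoint blocks $R_i$ threaded by $c$ along the $\gamma_i$. Indeed, by Lemma \ref{coordinates}, some system of arcs with the same endpoints and winding numbers threads such blocks, and an element of $\Mod(F,\fr)$ carries that system to the $\gamma_i$.

Apply Lemma \ref{coordinates} inside $R_i$ to replace $c\cap R_i$ by a non-separating arc with the same endpoints, whose winding number is greater by $d_i$. The resulting curve $c''$ is a closure, and it lies in $\V$ by Lemma \ref{blocks} with $m=1$. Its arcs have the same winding numbers as those of $c'$. Hence an element of $\Mod(F,\fr)$ carries $c''$ to $c'$, and $c'\in\V$ by Corollary \ref{full}.

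(ii) By Lemma \ref{coordinates}, we can choose closures $c,c'$ of $\mathbf{s},\mathbf{s}'$, with winding numbers $w,w'$, whose union does not separate $F$ and which meet in exactly one point, lying on their last arcs in $F$. Their oriented resolution $c''$ is a closure of $\mathbf{s}\mathbf{s}'$ with winding number $w+w'$. In the one-holed torus around $c\cup c'$, each of $c,c',c''$ is the image of a second under a twist along the third. So if two of them lie in $\V$, all three do. The claim follows from (i).

(iii) Take a closure $c\in\V$ of the given relation, threading a block on each of its two arcs in $F$. Consider the subarc of $c$ which joins the two blocks and contains $\epsilon$. Take two parallel copies of it, and join their ends by a non-separating arc in each block. By Lemma \ref{coordinates}, these arcs can be chosen so that the resulting curve has winding number zero. With a suitable orientation, it is a closure of $(\epsilon',\epsilon''^{-1})$. It lies in $\V$ by Lemma \ref{blocks} with $m=0$.

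(iv) By Lemma \ref{coordinates}, choose a closure $c$ with winding number $w$, threading disjoint blocks $R_1,\dots,R_l$ as follows. For $i<l$, the block $R_i$ meets $\partial F$ in a small neighbourhood of $\delta_i$ and contains all of $\gamma_i$. The block $R_l$ lies along $\gamma_l$. By (i), $c\in\V$. Replace $\gamma_i$ by $\delta_i$ for each $i<l$, and change the non-separating arc in $R_l$ to restore the total winding number $w$. The new curve lies in $\V$ by Lemma \ref{blocks} with $m=1$. It is isotopic to a closure of $(\epsilon)$.
\end{proof}

Orient the bands of $P$ outside the hub, and regard them as \emph{letters}. A string made of parallel copies of their cores spells a word in the letters and their inverses. Different strings can spell the same word, since the strands in a band can be ordered in different ways.

\begin{cor}\label{words}
Suppose that every letter occurs in a relation of length two. For non-empty words of length at most $L-2$, whether $(\mathbf{s};w)$ is a relation depends only on $w$ and on the word spelled by $\mathbf{s}$. This property is unchanged by
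\begin{itemize}
\item inserting or deleting a subword $\beta\beta^{-1}$ or $\beta^{-1}\beta$;
\item replacing an occurrence of a letter $\beta$ by $\beta'$, provided that $(\beta'\beta^{-1};0)$ is a relation.
\end{itemize}
\end{cor}

\begin{proof}
By rules (ii) and (iii), two consecutive arcs of a string which run through the same band in opposite directions can be inserted or deleted. This holds even if other strands lie between them, since (ii) only asks for disjointness.

To move a strand $\epsilon$ to another position $\epsilon'$ in its band, choose a third position $\epsilon''$. Insert $\epsilon''^{-1}\epsilon'$ after $\epsilon$, and then delete $\epsilon\epsilon''^{-1}$. So only the word matters. To replace $\beta$ by $\beta'$, insert $\beta^{-1}\beta'$ after $\beta$ using (ii), and cancel. Inverse letters are treated by reversing the string.
\end{proof}

\subsection{Placing a surface in the page}\label{model}

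We now turn the hypothesis on $c_1$ into a relation. The first step is to observe that stabilizing a page gives considerable freedom to modify any single attaching circle.

\begin{lemma}\label{legendrian}
Let a page of $(M,\xi)$ be obtained from a Weinstein $1$-handlebody $H$ by attaching $2$-handles, one of them along a null-homologous Legendrian knot $v\subset\partial H$. Let $v_0\subset\partial H$ be a Legendrian knot freely homotopic to $v$. Then there is another page, obtained from $H$ by attaching $2$-handles, in which one attaching circle is an iterated Legendrian stabilization of $v_0$ with the same rotation number as $v$.
\end{lemma}

\begin{proof}
Let $U$ be a Legendrian unknot with $tb=-1$ in a Darboux ball of $\partial H$, disjoint from the attaching link. It bounds a Lagrangian disc in $H$, so by \ref{F2} we may attach a handle along $U$. We may then slide $v$ over this handle \cite{DG}, carrying the other circles along by a contact isotopy. This does not change the rotation number of $v$. We use two instances of this move, and record only their effect on $v\subset\partial H$.

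First, let $U$ be unlinked from $v$ and next to it. The slide is a connected sum with a topologically trivial knot, and it lowers $tb$ by two. By the classification of Legendrian unknots \cite{EF}, it adds one stabilization of each sign to $v$. Smoothly isotopic Legendrian knots have a common stabilization \cite{FT,DG}. So by repeating this move we can replace $v$ by a stabilization of any Legendrian knot in its smooth isotopy class.

Second, suppose that a Darboux ball $B$ meets $v$ in two standard parallel strands. Let $U$ be a Legendrian meridian of one strand, and slide the other strand over it. Smoothly this is a band sum with the meridian along a short unknotted band, and so, up to a diffeomorphism of $B$, it is the standard crossing change.

Now take any crossing change of the smooth knot $v$. Isotope its crossing ball onto $B$, matching the model just described, and approximate the rest of the knot by Legendrian arcs. By the first move, we may replace $v$ by this knot, with some stabilizations placed outside $B$. The second move then performs the crossing change.

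Finitely many crossing changes bring $v$ into the smooth isotopy class of $v_0$. One more use of the first move finishes the proof.
\end{proof}

\begin{prop}\label{seed}
Let $\xi$ be a contact structure on $M$ with $c_1(\xi)$ large. Then $(M,\xi)$ has a page with a Lefschetz fibration whose fiber $P_1$ has connected boundary and a hub, and which has the following property. For some $h\geq1$, some distinct letters $x_1,y_1,\dots,x_h,y_h$, and some integer $w_0$ with $|w_0|>2h$, there is a relation $(\mathbf{s};w_0)$ in which $\mathbf{s}$ spells
$$\rho=[x_1,y_1]\cdots[x_h,y_h].$$
\end{prop}

\begin{proof}
Take $f:\Sigma_h\to M$ as in the definition of largeness, and let $d=\langle c_1(\xi),f_*[\Sigma_h]\rangle$. We may assume that $h\geq1$ and $|d|>2h$. Indeed, if $h=0$, precompose $f$ with a map of degree three from the torus. If $h\geq1$, pass to a connected threefold cover of $\Sigma_h$.

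\textbf{Step 1: a handle with boundary $\rho$.} By \ref{F1}, $f$ is homotopic into a page $W$. Give $\Sigma_h$ its usual cell structure, with $2h$ edges and one face. After creating cancelling pairs of $1$- and $2$-handles, we may assume that $f$ maps the edges to loops $x_j,y_j$ through $2h$ distinct $1$-handles. Let $H$ be the $1$-handlebody of $W$. The face defines an element of $\pi_2(W,H)$ with boundary $\rho$. This element is a product of $\pi_1(H)$-translates of the cores of the $2$-handles and of their inverses.

Attach one more handle along a small unknot with $tb=-1$. Slide it over the other handles as prescribed by this product. Legendrian handle additions and subtractions can be made along any homotopy class of paths \cite{DG}. We obtain a page with an attaching circle $v$ freely homotopic to $\rho$ in $\partial H$. The homology class carried by its handle is $f_*[\Sigma_h]$ plus the class of a Lagrangian sphere. Hence the rotation number of $v$ is $\pm d$.

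\textbf{Step 2: making it a closure.} Let $F$ be a regular neighbourhood of a rich tree, with connected boundary and genus at least $80h$. Let $P_0$ be $F$ with $2h$ bands $x_j,y_j$ attached. Since $F$ arises from a disc by Lefschetz stabilizations, the Lefschetz fibration with fiber $P_0$ and with the tree as vanishing cycles is the ball with $2h$ one-handles. Identify it with the corresponding part of $H$. Let $v_0\subset\partial H$ be the Legendrian realization of a closure of a string spelling $\rho$. By Lemma \ref{legendrian}, we may assume that $v$ is an iterated stabilization of $v_0$.

A Legendrian stabilization of a curve on a page is obtained by stabilizing the open book along a boundary-parallel arc and pushing the curve over the new band. The sign depends on the side of the curve from which this is done \cite[Lemma 3.3]{Et1}. The stabilization in question is the first half of an enlargement of the hub. Both sides of a closure can be joined to $\partial P_0$ within the hub, because its arcs do not separate. The push does not change the intersection numbers of these arcs with closed curves in the old hub, so they remain linearly independent.

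After enlarging the hub several times, $v$ is therefore a closure of a string spelling $\rho$. Add it as a vanishing cycle. The total space has $H_2\cong\Z$, generated by the thimble of $v$ plus a combination of thimbles of the tree. By \ref{F5}, the number $w_0=\wind(v)$ satisfies $|w_0|=|d|>2h$.

\textbf{Step 3: the rest of the page.} The whole page is obtained from this total space by attaching $1$- and $2$-handles. Extend the Lefschetz fibration using \ref{F4}, and stabilize until the fiber $P_1$ has connected boundary. After sliding the feet of the new bands onto $\partial F$, the subsurface $F$ is a hub of $P_1$. Extend the framing arbitrarily over the new bands.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

By \ref{F1}, we may assume that the almost contact structure is a contact structure $\xi$. Take $P_1$, $F$, $\rho$ and $w_0$ from Proposition \ref{seed}. Since $\partial F$ and $\partial P_1$ are connected, the number of letters is even, say $2n$, with $n\geq h$. Starting at a point of $\partial F\cap\partial P_1$, the boundary $\partial P_1$ spells a word $\mu$ of length $4n$. Set $L=8n+2$, and enlarge the hub to some genus $g_0\geq20L$.

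\subparagraph*{The final fiber.} Let $m\geq1$ and $r\geq0$ be integers, and let $\eta=\pm1$. They will be chosen at the end. Enlarge the hub $r$ more times. Then attach the following bands along consecutive intervals of $\partial F$, next to the interval which holds the old letters:
\begin{itemize}
\item a mirror image of the pattern of the $2n$ old bands, along which the boundary spells a copy $(\mu')^{-1}$ of $\mu^{-1}$ in new letters;
\item $m$ standard patterns of $2h$ bands each, labelled so that along the $i$-th one the boundary spells a copy $\rho_i^{\eta}$ of $\rho^{\eta}$ in new letters.
\end{itemize}
Both values of $\eta$ are possible, since $\rho^{-1}=[y_h,x_h]\cdots[y_1,x_1]$.

Each new letter $\beta'$ is a copy of an old letter $\beta$. Add a closure of $\beta'\beta^{-1}$ as a vanishing cycle, and extend the framing over $\beta'$ so that this closure has winding number zero. It runs over $\beta'$ once, so this is a Lefschetz stabilization.

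We have obtained a page of $(M,\xi)$ whose fiber $P$ has connected boundary and genus
$$g=g_0+r+2n+mh.$$
The boundary $\partial P$ spells $\mu(\mu')^{-1}\rho_1^\eta\cdots\rho_m^\eta$. Every letter occurs in a relation $(\beta'\beta^{-1};0)$, so Corollary \ref{words} applies.

\subparagraph*{The boundary is a relation.} Starting from Lemma \ref{rules}(iii) and inserting cancelling pairs, we see that $(\mu\mu^{-1};0)$ is a relation. So is $(\rho^\eta;\eta w_0)$. Replacing letters by their copies, one occurrence at a time, we get relations
$$(\mu(\mu')^{-1};0),\qquad(\rho_i^\eta;\eta w_0),\quad i=1,\dots,m.$$
Realize each of these words by the strands which run alongside $\partial P$. Consecutive strands are then joined by intervals of $\partial F$ as in Lemma \ref{rules}(iv). We obtain relations of length one,
$$(\epsilon_0;0),\qquad(\epsilon_i;\eta w_0),\quad i=1,\dots,m,$$
where $\epsilon_0,\dots,\epsilon_m$ are parallel to consecutive portions of $\partial P$.

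Join these arcs one at a time, using rules (ii) and (iv) for strings of length two. The result is a relation $(\epsilon;\eta mw_0)$, where $\epsilon$ and an interval $\delta\subset\partial F$ together form a curve parallel to $\partial P$. No string of length greater than $L$ has been used, however large $m$ is.

\subparagraph*{The pair of pants.} Let $b=\epsilon\cup\gamma$ be a closure in $\V$ with winding number $\eta mw_0$, and let $a=\delta\cup\gamma$. Then $a$ is a non-separating curve in $F$. A regular neighbourhood of $\epsilon\cup\delta\cup\gamma$ is a pair of pants, whose boundary curves are isotopic to $a$, $b$ and $\partial P$.

Orient these three curves as the boundary of the pair of pants, and choose $\eta$ so that $\wind(b)=m|w_0|$ for this orientation. Since $\wind(\partial P)=1-2g$, Poincar\'e--Hopf gives
\begin{align*}
\wind(a)&=2g-2-m|w_0|\\
&=2(g_0+2n-1)+2r-m(|w_0|-2h).
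\end{align*}
We have $|w_0|>2h$, and $g_0$ and $n$ do not depend on $m$ or $r$. So we can choose $m$ large and even, and then $r\geq0$, such that $\wind(a)=0$. By Corollary \ref{full}, $a\in\V$. Proposition \ref{criterion} now proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{finite}]
Fix maps of surfaces representing a basis of $H_2(M;\Z)$ modulo torsion. A class which is not large takes bounded values on them, so there are only finitely many such classes. Each is the Chern class of finitely many $\mathrm{spin}^c$ structures. This proves the first claim. If $M$ is almost contact and $b_2(M)>0$, then it has infinitely many $\mathrm{spin}^c$ structures, which gives the second.
\end{proof}

\section{The simply connected case}\label{sc}

When $c_1=0$, closed fibers of genus at least two cannot occur. We use fibers of genus one instead, and identify the resulting manifold by its homology.

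\subsection{Elliptic pages}

\begin{lemma}\label{elliptic}
Given integers $k_1,\dots,k_m\geq2$ and $r\geq0$, there is a simply connected genus one Lefschetz fibration $X\to\D^2$, with an adapted form $\omega$, such that $H_2(X;\Z)$ has a basis of embedded $(-2)$-spheres with the following properties. The twist along each of them lies in $\G(X,\omega)$. The basis contains $m$ disjoint pairs $\{u_j,v_j\}$ with $u_j\cdot v_j=k_j$, and at least $r$ further elements.
\end{lemma}

\begin{proof}
Let $a,b$ be curves in the torus meeting once. Take as vanishing cycles $m$ copies of the sequence
$$b,a,a,a,a,a,b,a,a,a,a,a,$$
followed by one $b$ and $r+2$ copies of $a$. Then $X$ is simply connected. It has an adapted form, obtained as in the proof of Proposition \ref{criterion} by capping off a fibration by one-holed tori.

The thimbles give an exact sequence
$$0\to\Z\to H_2(X)\to\Z^{\{\text{critical values}\}}\to H_1(T^2)\to0,$$
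in which $\Z$ is generated by the fiber. Two critical values with the same vanishing cycle determine a matching sphere, by joining their distinguished paths near the base point. Changing the matching isotopy by a full turn around the torus changes the class of the sphere by the fiber class. Choose a spanning tree on the set of critical values of type $a$, and another on those of type $b$. The spheres of their edges, together with one sphere changed in this way, form a basis of $H_2(X)$. Their twists lie in $\G(X,\omega)$ by Lemma \ref{twist}.

We may choose the trees so that, for each copy of the displayed sequence, the basis contains the sphere $t$ joining the two $b$'s, and spheres $s_1,\dots,s_5$ pairing the first five $a$'s with the last five. With suitable orientations, $t\cdot s_i=1$, and $s_i\cdot s_j=0$ for $i\neq j$.

The spheres $t,s_1,\dots,s_4$ are the simple roots of the affine root system $\widetilde{D}_4$, with null root $z=2t+s_1+\dots+s_4$. For every $l\in\Z$, the classes $t+lz$ and $s_1+lz$ are real roots, and
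$$(t+lz)\cdot s_5=2l+1,\qquad(s_1+lz)\cdot s_5=2l.$$
Every real root is the image of a simple root under the Weyl group. So, in the $j$-th copy, some product $\psi$ of twists along $t,s_1,\dots,s_4$ takes one of these spheres to a sphere $u_j$ with $u_j\cdot s_5=k_j$. Put $v_j=s_5$, and replace $t,s_1,\dots,s_4$ by their images under $\psi$. The images span the same lattice, and their twists are conjugate in $\G(X,\omega)$ to the old ones.
\end{proof}

\subsection{Proof of Theorem \ref{simply}}

Let $M$ be simply connected. A non-zero class in $H^2(M;\Z)$ is non-zero on a sphere, and hence large. By Theorem \ref{main}, we may therefore assume that $c_1=0$. Then $M$ is spin, and there is only one homotopy class with $c_1=0$, since $H^2(M;\Z)$ is torsion-free. By Smale's theorem \cite{Sm}, a closed simply connected spin $5$-manifold is determined by its second homology, which has the form
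$$H_2(M;\Z)\cong\Z^r\oplus\bigoplus_{j=1}^m(\Z/k_j)^2.$$
Reversing the coorientation of a foliation reverses the induced orientation. It is thus enough to find a simply connected manifold with this homology which carries a symplectic foliation with $c_1=0$.

Take $(X,\omega)$ from Lemma \ref{elliptic}. For $\psi\in\G(X,\omega)$, the manifold $M'=\OB(X,\psi)$ is simply connected, and it has a symplectic foliation $\mathcal{F}$ by Proposition \ref{glue}. The exact sequence of the pair $(M',X)$ gives
$$H_2(M')=\coker\big(\var(\psi):H_2(X,\partial X)\to H_2(X)\big),$$
where $\var(\psi)$ sends a relative cycle $x$ to $\psi(x)-x$. For each sphere $S$ of the basis, $\tau_S$ preserves $c_1(X)$ and sends $[S]$ to $-[S]$. Hence $c_1(X)=0$. As $H_2(X)\to H_2(M')$ is onto, it follows that $c_1(T\mathcal{F})=0$.

It remains to choose $\psi$. We use the formulas
$$\var(\tau_S)(x)=(x\cdot S)S,\qquad\var(\psi\psi')=\var(\psi)\circ\psi'_*+\var(\psi').$$
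Partition the basis into the pairs $\{u_j,v_j\}$ and singletons, and write accordingly $H_2(X)=B_1\oplus\dots\oplus B_q$. Intersection numbers give an isomorphism
$$(p_1,\dots,p_q):H_2(X,\partial X)\to B_1^*\oplus\dots\oplus B_q^*.$$
Define $\psi_i$ to be $(\tau_{u_j}\tau_{v_j})^2$ for a pair, the identity for $r$ of the singletons, and $\tau_S$ for every other singleton $\{S\}$. Then $\var(\psi_i)=V_i\circ p_i$ for a map $V_i:B_i^*\to B_i$.

For the two kinds of singleton, $\coker V_i$ is $\Z$ and $0$ respectively. For a pair $\{u,v\}$ with $u\cdot v=k$, let $\chi=\tau_u\tau_v$. Its variation induces an isomorphism $B_i^*\to B_i$, being triangular with unit diagonal, and $\var(\chi^2)=(1+\chi_*)\var(\chi)$. We compute
$$(1+\chi_*)u=k^2u+kv,\qquad(1+\chi_*)v=-ku.$$
So the image of $V_i$ is $kB_i$, and $\coker V_i=(\Z/k)^2$.

Finally, set $\psi=\psi_1\cdots\psi_q$. The $B_i$-component of $\var(\psi)(x)$ is
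$$V_i\big(p_i((\psi_{i+1}\cdots\psi_q)_*x)\big).$$
The argument of $V_i$ is $p_i(x)$ plus a linear function of $p_{i+1}(x),\dots,p_q(x)$. Therefore $\var(\psi)$ is the composition of an isomorphism with $\bigoplus_iV_i$. We conclude that $H_2(M')\cong\bigoplus_i\coker V_i\cong H_2(M)$, as required. \qed

\begin{thebibliography}{KKMM}

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg, E. Murphy, Existence and classification of overtwisted contact structures in all dimensions. Acta Math. 215 (2015).

\bibitem[BHH]{BHH} J. Breen, K. Honda, Y. Huang, The Giroux correspondence in arbitrary dimensions. arXiv:2307.02317.

\bibitem[CS]{CS} A. Calderon, N. Salter, Framed mapping class groups and the monodromy of strata of abelian differentials. J. Eur. Math. Soc. 25 (2023).

\bibitem[CPP]{CPP} R. Casals, D. Pancholi, F. Presas, Almost contact 5-manifolds are contact. Ann. of Math. 182 (2015).

\bibitem[DG]{DG} F. Ding, H. Geiges, Handle moves in contact surgery diagrams. J. Topol. 2 (2009).

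\bibitem[El]{El} Y. Eliashberg, A few remarks about symplectic filling. Geom. Topol. 8 (2004).

\bibitem[EF]{EF} Y. Eliashberg, M. Fraser, Topologically trivial Legendrian knots. J. Symplectic Geom. 7 (2009).

\bibitem[Et1]{Et1} J. Etnyre, Planar open book decompositions and contact structures. Int. Math. Res. Not. (2004).

\bibitem[Et2]{Et2} J. Etnyre, Lectures on open book decompositions and contact structures. Clay Math. Proc. 5, Amer. Math. Soc., 2006.

\bibitem[EO]{EO} J. Etnyre, B. Ozbagci, Invariants of contact structures from open books. Trans. Amer. Math. Soc. 360 (2008).

\bibitem[FF]{FF} R. L. Fernandes, P. Frejlich, An $h$-principle for symplectic foliations. Int. Math. Res. Not. (2012).

\bibitem[FT]{FT} D. Fuchs, S. Tabachnikov, Invariants of Legendrian and transverse knots in the standard contact space. Topology 36 (1997).

\bibitem[GT]{GT} F. Gironella, L. Toussaint, Existence of conformal symplectic foliations on closed manifolds. Preprint, 2021.

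\bibitem[Gi]{Gi} E. Giroux, G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures. Proceedings of the ICM, Vol. II (Beijing, 2002).

\bibitem[GP]{GP} E. Giroux, J. Pardon, Existence of Lefschetz fibrations on Stein and Weinstein domains. Geom. Topol. 21 (2017).

\bibitem[Go]{Go} R. Gompf, Toward a topological characterization of symplectic manifolds. J. Symplectic Geom. 2 (2004).

\bibitem[HH]{HH} K. Honda, Y. Huang, Convex hypersurface theory in contact topology. arXiv:1907.06025.

\bibitem[KKMM]{KKMM} N. Kasuya, H. Kodama, Y. Mitsumatsu, A. Mori, Lefschetz fibrations on the Milnor fibers of cusp and simple elliptic singularities. Preprint, 2021.

\bibitem[Ka]{Ka} N. Kawazumi, The mapping class group orbits in the framings of compact surfaces. Q. J. Math. 69 (2018).

\bibitem[KS]{KS} M. Khovanov, P. Seidel, Quivers, Floer cohomology, and braid group actions. J. Amer. Math. Soc. 15 (2002).

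\bibitem[vK]{vK} O. van Koert, Lecture notes on stabilization of contact open books. M\"unster J. Math. 10 (2017).

\bibitem[LVW]{LVW} S. Lisi, J. Van Horn-Morris, C. Wendl, On symplectic fillings of spinal open book decompositions I: Geometric constructions. arXiv:1810.12017.

\bibitem[Mit]{Mit} Y. Mitsumatsu, Leafwise symplectic structures on Lawson's foliation. J. Symplectic Geom. 16 (2018).

\bibitem[Mo]{Mo} A. Moreno, Algebraic and Giroux torsion in higher-dimensional contact manifolds. arXiv:1903.11880.

\bibitem[Mori]{Mori} A. Mori, A note on Mitsumatsu's construction of a leafwise symplectic foliation. Int. Math. Res. Not. (2019).

\bibitem[OT]{OT} B. Osorno Torres, Codimension-one symplectic foliations: constructions and examples. PhD thesis, Utrecht University, 2015.

\bibitem[RW]{RW} O. Randal-Williams, Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces. J. Topol. 7 (2014).

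\bibitem[Se]{Se} P. Seidel, Fukaya categories and Picard--Lefschetz theory. European Mathematical Society, 2008.

\bibitem[Sm]{Sm} S. Smale, On the structure of 5-manifolds. Ann. of Math. 75 (1962).

\bibitem[Th]{Th} W. Thurston, Existence of codimension-one foliations. Ann. of Math. 104 (1976).

\bibitem[Wen]{Wen} C. Wendl, Open book decompositions and stable Hamiltonian structures. Expo. Math. 28 (2010).

\end{thebibliography}

\end{document}
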